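\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{remark1}{Remark 1}
\newtheorem*{remark2}{Remark 2}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\A}{\mathcal A}
\newcommand{\U}{\mathcal U}
\newcommand{\CL}{\mathcal C_\Lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ran}{Ran}

\title{Maximal functions of convex bodies below the exponent $3/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
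\maketitle

\begin{abstract}
Let $M_B$ be the Hardy--Littlewood maximal operator over the dilates of a symmetric convex body $B\subset\R^d$. For $p>3/2$ its norm on $L^p$ is bounded independently of $B$ and $d$, by theorems of Bourgain and Carbery from 1986. For $1<p<3/2$ the known general bounds grow like a power of $d$.

We prove that $\|M_B\|_{p\to p}\le C_p\psi_B^{16}$ for every $p>1$, where $\psi_B$ is the Kannan--Lov\'asz--Simonovits (KLS) constant of $B$. Hence $\|M_B\|_{p\to p}\le C_p(\log d)^8$ for all bodies, and the KLS conjecture implies the dimension free bound for all bodies and all $p>1$. For unconditional bodies we prove the dimension free bound without any further hypothesis.
\end{abstract}

\section{Introduction}

\subsection{Motivation and informal overview}

For a symmetric convex body $B\subset\R^d$ put
$$\A_tf(x)=\frac1{|B|}\int_Bf(x-ty)\,dy,\qquad M_Bf=\sup_{t>0}\A_t|f|.$$
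If $m$ is the Fourier transform of $|B|^{-1}\chi_B$, then $\A_t=m(ti\partial_1,\ldots,ti\partial_d)$ is a joint spectral multiplier of the partial derivatives. Wr\'obel \cite[Chapter 5]{Wr} showed that a holomorphic joint functional calculus yields dimension free $L^p$ bounds for Riesz transforms. The multipliers $m(t\xi)$ are too rough for such a calculus, since $m$ oscillates and may decay only like $|\xi|^{-1}$. They are the subject of a central question about dimension free estimates: is
\begin{equation}\label{eq:conj}
\|M_B\|_{p\to p}\le C_p,\qquad 1<p<\infty,
\end{equation}
with a constant independent of $B$ and $d$?

The exponent $3/2$ enters as follows. Restrict $t$ to $[1,2]$ and the frequencies to size $1/\sigma$. On $L^2$ the maximal operator gains a factor $\sigma^{1/2}$. Near $L^1$ the obvious argument loses $1/\sigma$, which is the number of radii one has to sample. The gain and the loss balance at $p=3/2$.

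We show that the loss is only $\sigma^{-\eps}$. The argument is not linear and uses positivity. For $f\ge0$, the average $\A_tf$ smoothed at scale $\sigma$ is bounded pointwise by $1+O(\eps)$ times the average smoothed at scale $2\sigma$, plus an error. The $q$-th power of the error has integral about $\sigma$, for any $q\in(1,2]$, and this pays for the $1/\sigma$ radii. The geometric reason is that, from a typical point of $B$, the boundary is felt at scale $\sigma$ in only a fraction $\sigma$ of the directions. For unconditional bodies this is a one-dimensional computation. For general bodies some directions are exceptional, and we treat them by decomposing the uniform measure into log-concave measures of small dimension.

\subsection{Summary of known results}

For the Euclidean ball, \eqref{eq:conj} is due to Stein; see \cite{StSt}. For an arbitrary body, Stein and Str\"omberg \cite{StSt} bounded the weak type $(1,1)$ constant by $Cd\log d$. Bourgain \cite{B1} proved \eqref{eq:conj} for $p=2$. He \cite{B2} and Carbery \cite{Car} extended it to $p>3/2$.

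Below $3/2$, M\"uller \cite{Mu} obtained bounds in terms of the isotropic constant and the largest hyperplane projection of $B$. They give \eqref{eq:conj} for the $\ell^q$ balls with $q<\infty$, with constants depending on $q$. The cube was settled by Bourgain \cite{B3}, using its product structure and Pisier's holomorphic semigroup theorem. A full account is given in \cite{DGM}.

Recent progress concerns Euclidean balls, at the endpoint $p=1$ \cite{SS} and on $\Z^d$ \cite{HNW}. We know of no earlier bound for general bodies and $p<3/2$ that is smaller than a power of $d$, and of no earlier proof of \eqref{eq:conj} for all unconditional bodies.

\subsection{Setting and main results}

The norm of $M_B$ does not change under invertible linear maps. We therefore always place $B$ in isotropic position: a vector $Y$ distributed uniformly on $B$ satisfies $\E\,Y\otimes Y=I$. The KLS constant $\psi_B$ is the least number $\psi\ge1$ such that
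\begin{equation}\label{eq:cheeger}
\E|w(Y)-\E w(Y)|\le\psi\,\E|\nabla w(Y)|
\end{equation}
for all $w\in C^1(\R^d)$. Up to a universal factor it is the reciprocal of the Cheeger constant of $B$. The KLS conjecture \cite{KLS} asserts that $\psi_B\le C$. Klartag \cite{K2} proved that $\psi_B\le C\sqrt{\log d}$ for $d\ge2$.

\begin{thm}\label{thm:main}
For every $1<p<\infty$ there is a constant $C_p$, depending only on $p$, such that every symmetric convex body $B$, in any dimension, satisfies
$$\|M_B\|_{p\to p}\le C_p\,\psi_B^{16}.$$
\end{thm}

\begin{cor}\label{cor:log}
We have $\|M_B\|_{p\to p}\le C_p(\log d)^8$ for all $1<p<\infty$, $d\ge2$ and $B\subset\R^d$. Moreover, the KLS conjecture implies \eqref{eq:conj}.
\end{cor}

A body is unconditional if, in some basis, it is invariant under all changes of sign of the coordinates.

\begin{thm}\label{thm:unc}
Inequality \eqref{eq:conj} holds for all unconditional convex bodies.
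\end{thm}

\begin{remark1}
Theorem \ref{thm:unc} contains the results for the cube and the $\ell^q$ balls, now uniformly in $q$. It also covers the unit balls of Orlicz, Lorentz and mixed-norm sequence spaces.
\end{remark1}

\begin{remark2}
For general bodies we do not remove the logarithm ourselves; it is inherited from \cite{K2}. To our knowledge, sharper bounds on $\psi_B$, including proofs of the KLS conjecture, have been announced in recent preprints. We have not verified them and do not use them. Any such bound can be inserted into Theorem \ref{thm:main}.
\end{remark2}

\subsection{Notation and terminology}

Constants never depend on $d$ or $B$. We write $\|\cdot\|_p$ for the norm of $L^p(\R^d)$, and $[\xi]_r=(\E|\xi|^r)^{1/r}$ for a random variable or vector $\xi$. The letter $G$, with or without decorations, denotes a standard Gaussian vector. The heat semigroup is $P_sf(x)=\E f(x+\sqrt s\,G)$. Matrices carry the Hilbert--Schmidt inner product, and $\preceq$ is the order of quadratic forms.

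Applying \eqref{eq:cheeger} to a signed power of $w$ minus its median gives
\begin{equation}\label{eq:poinc}
[w(Y)-\E w(Y)]_r\le2r\psi_B\,[\nabla w(Y)]_r,\qquad1\le r<\infty.
\end{equation}

For $\Lambda\ge1$, let $\CL$ be the class of compactly supported probability measures $\nu$ such that $e^{|y|^2/2\Lambda^2}\nu(dy)$ is log-concave. Such a measure may live on a proper affine subspace. We write $A(\nu)$ for its covariance matrix and $\dim\nu$ for the rank of $A(\nu)$.

The following standard facts are used freely.
\begin{itemize}
\item (Stein \cite{St}.) $\|\sup_sP_s|f|\|_q\le C_q\|f\|_q$ for $q>1$.
\item (Bourgain \cite{B1}.) In isotropic position, $|\xi||m(\xi)|+|\langle\xi,\nabla m(\xi)\rangle|\le C$.
\item For a unit vector $\theta$, the variable $\langle\theta,Y\rangle$ has density at most $C$, and $[\langle\theta,Y\rangle]_r\le Cr$. Convolutions and weak limits of log-concave measures are log-concave.
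\item (Brascamp--Lieb \cite{BL}.) If a probability measure on a Euclidean space equals $e^{-\langle Qy,y\rangle/2}$ times a log-concave measure, with $Q$ positive definite, then its covariance is $\preceq Q^{-1}$. In particular $A(\nu)\preceq\Lambda^2I$ for $\nu\in\CL$.
\item (Caffarelli \cite{Caf}.) If $\nu\in\mathcal C_1$ is full-dimensional, then the Brenier map $T$ from the standard Gaussian measure to $\nu$ is Lipschitz, with symmetric Jacobian $0\preceq\nabla T\preceq I$.
\end{itemize}

\subsection{Outline of the paper}

Section \ref{sec:gen} deduces a maximal inequality from a single geometric condition, (REP). Section \ref{sec:unc} verifies this condition for unconditional bodies, and Section \ref{sec:arb} verifies it for arbitrary bodies. The last two sections can be read independently of each other.

\section{A general maximal theorem}\label{sec:gen}

The condition below says that the Laplacian, tested against the smoothed uniform measure on $B$, is the sum of two terms. One is of first order, with coefficients of size about $\sigma^{-1/2}$ rather than $\sigma^{-1}$. The other is of second order, and is small against each fixed matrix.

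\begin{defi}\label{def:rep}
Let $N\ge1$ and let $\kappa=(\kappa_r)_{r\ge2}$ be positive constants. We say that $B$ satisfies \textup{(REP)} with constants $N,\kappa$ if the following holds for all $\sigma,\beta\in(0,1]$ and all matrices $\varrho\succeq0$. On some probability space there are a vector $Y$ uniform on $B$, a Gaussian $G$ independent of $Y$, a random vector $v$ and a random matrix $E$ such that, with $Z=Y+\sigma G$:
\begin{enumerate}
\item[(R1)] for every smooth $\phi$ whose derivatives of all orders are bounded,
$$\E\,\Delta\phi(Z)=\E\big[\langle v,\nabla\phi(Z)\rangle+\tr(E\nabla^2\phi(Z))\big];$$
\item[(R2)] $\E\langle\varrho v,v\rangle\le N\beta^{-10}\sigma^{-1}\log^2(2/\sigma)\,\tr\varrho$;
\item[(R3)] $[\tr(EH)]_r\le\kappa_r\beta\|H\|_{\HS}$ for all $r\ge2$ and all symmetric matrices $H$.
\end{enumerate}
\end{defi}

\begin{thm}\label{thm:gen}
If $B$ satisfies \textup{(REP)} with constants $N,\kappa$, then $\|M_B\|_{p\to p}\le C_{p,\kappa}N$ for all $1<p<\infty$.
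\end{thm}

Until the proof of the theorem we fix $q\in(1,2]$, $\eps\in(0,1/20)$ and a non-zero function $0\le f\in C_c(\R^d)$. Constants may depend on $q,\eps,\kappa$. Set
$$g_s=P_sf,\qquad u(t,s)=\E\,g_s(\cdot-tY),\qquad\Theta(s)=\|g_s\|_q^q-\|g_{2s}\|_q^q\ge0.$$
By telescoping,
\begin{equation}\label{eq:tele}
\sum_{k\in\Z}\Theta(2^ks)\le\|f\|_q^q,\qquad\int_0^\infty\Theta(s)\,\frac{ds}s\le\|f\|_q^q.
\end{equation}

The key ingredient is the following estimate, in which the loss can be made an arbitrarily small power.

\begin{pro}\label{pro:loss}
Assume \textup{(REP)}. For $j\ge0$ let
$$\U_jf=\sup_{k\in\Z}\ \sup_{2^k\le t\le2^{k+1}}u(t,4^{k-j}).$$
Then $\|\U_jf\|_q\le CN2^{12\eps j}\|f\|_q$.
\end{pro}

We need two lemmata.

\begin{lem}\label{lem:heat}
For every $r\ge2$,
$$\int g_s^q\bigg(\Big|\frac{\sqrt s\,\nabla g_s}{g_s}\Big|^r+\Big\|\frac{s\nabla^2g_s}{g_s}\Big\|_{\HS}^r\bigg)dx\le C_r\,\Theta(s/2).$$
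\end{lem}

\begin{proof}
Fix $x$ and put $w=g_{s/2}(x+\sqrt{s/2}\,G)/g_s(x)$ and $D=\E w^q-1$. Then $\E w=1$, and at the point $x$
$$\sqrt{s/2}\,\frac{\nabla g_s}{g_s}=\E[wG],\qquad\frac s2\,\frac{\nabla^2g_s}{g_s}=\E[w(G\otimes G-I)].$$
Let $\xi$ be either $\langle\theta,G\rangle$ with $|\theta|=1$, or $\langle HG,G\rangle-\tr H$ with $\|H\|_{\HS}=1$. Then $\E\xi=0$ and $[\xi]_\rho\le C_\rho$ for every $\rho$. We claim that $|\E w\xi|^r\le C_rD$.

Suppose $D\le1$. We have $w^q-1-q(w-1)\ge c_q\min(|w-1|^2,|w-1|^q)$. Splitting according to whether $|w-1|\le1$, and using H\"older's inequality, we get
$$|\E w\xi|=|\E(w-1)\xi|\le C(D^{1/2}+D^{1/q})\le CD^{1/2}.$$
Suppose $D>1$, and define $q_1>1$ by $1/q_1=(1-1/r)+1/(qr)$. Then
$$|\E w\xi|\le C_r[w]_{q_1}\le C_r[w]_q^{1/r}\le C_r(2D)^{1/r}.$$
This proves the claim. Take the supremum over $\theta$ and $H$. It remains to note that $g_s^qD=P_{s/2}(g_{s/2}^q)-g_s^q$, whose integral is $\Theta(s/2)$.
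\end{proof}

\begin{lem}\label{lem:der}
Let $r=2/\eps$.
\begin{enumerate}
\item[(i)] For $t\ge0$ and $s,\delta>0$,
$$\|(\delta|\partial_tu|-\eps u)_+\|_q^q\le C(\delta/\sqrt s)^r\,\Theta(s/2).$$
\item[(ii)] If \textup{(REP)} holds and $\sigma:=\sqrt{s/2}/t\le1$, then
$$\|(s|\partial_su|-\eps u)_+\|_q^q\le CN\sigma^{1-11\eps}\,\Theta(s/4).$$
\end{enumerate}
\end{lem}

\begin{proof}
Both parts rest on one observation. Let $g>0$, let $X$ be a random vector, and let $S=S_1+S_2$ be a random function on $\R^d$, possibly dependent on $X$. Suppose that $u(x)=\E g(x-X)$ and $F(x)=\E(gS)(x-X)$. Then
$$(|F|-\eps u)_+(x)\le\E\big[g\,(|S|-\eps)_+\big](x-X).$$
Since $q\le2\le r$, we have $(|S|-\eps)_+^q\le C(S_1^2+|S_2|^r)$. Apply Jensen's inequality and Fubini's theorem, and remove the shift by $X$ using translation invariance. This gives
\begin{equation}\label{eq:obs}
\|(|F|-\eps u)_+\|_q^q\le C\int g(x)^q\,\big(\E S_1(x)^2+\E|S_2(x)|^r\big)\,dx.
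\end{equation}

For (i) take $g=g_s$, $X=tY$, $S_1=0$ and $S_2=-\delta\langle Y,\nabla g\rangle/g$. Then $F=\delta\,\partial_tu$ and $\E|S_2|^r\le C\delta^r|\nabla g/g|^r$. Lemma \ref{lem:heat} gives the bound.

For (ii) take $g=g_{s/2}$, and apply (REP) with
$$\beta=\sigma^\eps,\qquad\varrho=s\int g^{q-2}\,\nabla g\otimes\nabla g\,dx.$$
By Lemma \ref{lem:heat}, $\tr\varrho\le C\Theta(s/4)$. Let $X=tZ$. Since $t^2\sigma^2=s/2$, we have $u(t,s)=\E g(\cdot-X)$ and $s\partial_su=\frac s2\E\,\Delta g(\cdot-X)$. Property (R1) for $\phi(z)=g(x-tz)$ shows that $F=s\partial_su$ has the required form, with
$$S_1=-\frac s{2t}\,\frac{\langle v,\nabla g\rangle}g,\qquad S_2=\frac s2\,\frac{\tr(E\nabla^2g)}g.$$
By (R2),
$$\int g^q\,\E S_1^2\,dx=\frac{\sigma^2}2\,\E\langle\varrho v,v\rangle\le CN\sigma^{1-11\eps}\,\Theta(s/4).$$
By (R3) and Lemma \ref{lem:heat},
$$\int g^q\,\E|S_2|^r\,dx\le C\beta^r\Theta(s/4)=C\sigma^2\Theta(s/4).$$
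Now (ii) follows from \eqref{eq:obs}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:loss}]
For $\tau\ge0$ and $\delta,s>0$ put
\begin{align*}
e'(\tau,\delta,s)&=\frac1\delta\int_\tau^{\tau+\delta}(\delta|\partial_tu|-\eps u)_+(t,s)\,dt,\\
e''(\tau,s)&=\int_s^{4s}(s'|\partial_{s}u|-\eps u)_+(\tau,s')\,\frac{ds'}{s'}.
\end{align*}
Gronwall's inequality gives, pointwise on $\R^d$,
\begin{equation}\label{eq:gron}
\begin{split}
\sup_{\tau\le t\le\tau+\delta}u(t,s)&\le e^\eps\big(u(\tau,s)+e'(\tau,\delta,s)\big),\\
u(\tau,s)&\le4^\eps\big(u(\tau,4s)+e''(\tau,s)\big).
\end{split}
\end{equation}

Let $j=0$. We use the first inequality with $\tau=0$, $\delta=2^{k+1}$ and $s=4^k$. Since $u(0,s)=P_sf$,
$$\U_0f\le e^\eps\Big(\sup_sP_sf+\sup_ke'(0,2^{k+1},4^k)\Big).$$
Bound the last supremum by the $\ell^q$ norm in $k$. Lemma \ref{lem:der}(i), \eqref{eq:tele} and Stein's theorem give $\|\U_0f\|_q\le C\|f\|_q$.

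Let $j\ge1$. Put $n=\lceil2^{(1+\eps)j}\rceil$ and $s_k=4^{k-j}$. Divide $[2^k,2^{k+1}]$ into $n$ intervals of length $\delta_k=2^k/n$, with left endpoints $\tau_{k,i}$. We have $u(\tau_{k,i},4s_k)\le\U_{j-1}f$ and $4e<2^4$. So \eqref{eq:gron} yields
$$\U_jf\le2^{4\eps}(\U_{j-1}f+\mathcal E_j),\qquad\mathcal E_j=\sup_{k,i}\big(e'(\tau_{k,i},\delta_k,s_k)+e''(\tau_{k,i},s_k)\big).$$
Here $(\delta_k/\sqrt{s_k})^r\le4^{-j}$. Throughout the integral defining $e''$, the parameter $\sigma$ of Lemma \ref{lem:der} is at most $1$ and is comparable to $2^{-j}$. Replacing the supremum by a sum and using that lemma, we obtain
\begin{align*}
\|\mathcal E_j\|_q^q&\le Cn\sum_k\Big(4^{-j}\Theta(s_k/2)+N2^{-(1-11\eps)j}\int_{s_k}^{4s_k}\Theta(s/4)\,\frac{ds}s\Big)\\
&\le CN2^{12\eps j}\|f\|_q^q.
\end{align*}
Since $N\ge1$, it follows that $\|\mathcal E_j\|_q\le CN2^{12\eps j}\|f\|_q$. Iterating the recursion for $\U_jf$ finishes the proof.
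\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gen}]
The remaining argument is the standard one from \cite{B1,B2,Car}. For $j\ge1$ let
$$\mathcal M_jf=\sup_{k\in\Z}\ \sup_{2^k\le t\le2^{k+1}}\big|\A_t(P_{4^{k-j}}-P_{4^{k-j+1}})f\big|.$$
For $0\le f\in C_c(\R^d)$ we have $M_Bf\le\U_0f+\sum_{j\ge1}\mathcal M_jf$. By Proposition \ref{pro:loss} and density,
$$\|\mathcal M_j\|_{q\to q}\le CN2^{12\eps j}.$$

Next we estimate $\mathcal M_j$ on $L^2$. Let $b_k(\xi)$ be the symbol of $P_{4^{k-j}}-P_{4^{k-j+1}}$. Then $|b_k|\le C\min(x,1/x)$, where $x=4^{k-j}|\xi|^2$. Bourgain's estimates therefore give
\begin{align*}
\sum_k\int_{2^k}^{2^{k+1}}|m(t\xi)b_k(\xi)|^2\,\frac{dt}t&\le C4^{-j},\\
\sum_k\int_{2^k}^{2^{k+1}}|t\partial_tm(t\xi)\,b_k(\xi)|^2\,\frac{dt}t&\le C.
\end{align*}
On each interval $[2^k,2^{k+1}]$ we have $\sup|F|^2\le C\int(|F|^2+|F||tF'|)\,dt/t$. The Cauchy--Schwarz inequality and Plancherel's theorem now show that $\|\mathcal M_j\|_{2\to2}\le C2^{-j/2}$.

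Let $1<p<2$. Take $q=(1+p)/2$, define $\vartheta\in(0,1)$ by $1/p=(1-\vartheta)/q+\vartheta/2$, and take $\eps=\vartheta/50$. Interpolation gives $\|\mathcal M_j\|_{p\to p}\le CN2^{-\vartheta j/4}$, which is summable in $j$. Proposition \ref{pro:loss} with $q=p$ bounds $\U_0$. By density and Fatou's lemma, the resulting estimate for $M_B$ extends to all of $L^p$. For $p\ge2$ we interpolate with the trivial bound on $L^\infty$.
\end{proof}

\section{Unconditional bodies}\label{sec:unc}

Here the second order term in (R1) is not needed, and Theorem \ref{thm:unc} reduces to a computation on an interval.

\begin{proof}[Proof of Theorem \ref{thm:unc}]
After a linear change of variables, $B$ is isotropic and invariant under changes of sign of the standard coordinates. Take $E=0$ and $v=\sigma^{-1}\E[G\mid Z]$. Then (R3) is trivial, and (R1) is Gaussian integration by parts. By symmetry the matrix $\E\,v\otimes v$ is diagonal. So (R2) holds with a universal $N$ once we show that
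\begin{equation}\label{eq:unc}
\E v_i^2\le C/\sigma,\qquad i=1,\ldots,d.
\end{equation}

Given the other coordinates of $Y$, the variable $Y_i$ is uniform on some interval $[-\ell,\ell]$. By Jensen's inequality, $\E v_i^2$ can only increase if in the definition of $v_i$ we also condition on the other coordinates of $Y$ and $G$. Hence $\E v_i^2\le\E\,\mathcal I(\ell)$, where $\mathcal I(\ell)=\int(h')^2/h$ and $h$ is the density of the uniform law on $[-\ell,\ell]$ convolved with $N(0,\sigma^2)$.

If $\ell\le\sigma$, then $\mathcal I(\ell)\le\sigma^{-2}\le(\sigma\ell)^{-1}$. Let $\ell\ge\sigma$, and let $\gamma$ be the standard normal density. For $z\ge0$ and $w=(z-\ell)/\sigma$,
$$|h'(z)|\le\frac{\gamma(w)}{2\ell\sigma},\qquad h(z)\ge\frac1{2\ell}\int_w^{w+2}\gamma\ge\frac{c\,\gamma(w)}{\ell(1+|w|)}.$$
So in both cases $\mathcal I(\ell)\le C/(\sigma\ell)$.

The projection of $B$ onto $e_i^\perp$ equals $B\cap e_i^\perp$. Therefore $\E\ell^{-1}=2|B\cap e_i^\perp|/|B|$. This is twice the density of $Y_i$ at $0$, so it is at most $C$. We have proved \eqref{eq:unc}, and Theorem \ref{thm:gen} applies.
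\end{proof}

\section{Arbitrary convex bodies}\label{sec:arb}

Theorem \ref{thm:main} follows from Theorem \ref{thm:gen} and the main result of this section. Throughout we write $\psi=\psi_B$.

\begin{thm}\label{thm:rep}
Every symmetric convex body satisfies \textup{(REP)} with $N=C\psi^{16}$ and with universal constants $\kappa_r$.
\end{thm}

Without symmetry we can prove \eqref{eq:unc} only on average over the directions, and this is the content of Lemma \ref{lem:trace}. An average suffices if the eigenvalues of $\varrho$ are comparable. In general we must treat the $k$ leading eigenvectors of $\varrho$ at a cost proportional to $k$ rather than $d$. For this purpose Lemma \ref{lem:leaf} splits a measure into pieces of dimension $O(k)$, while changing the relevant part of the covariance very little in a weak sense. Both lemmata concern the class $\CL$. Lemma \ref{lem:first} provides the passage to this class, and is the only place where $\psi$ is used.

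\subsection{A trace estimate}

\begin{lem}\label{lem:trace}
Let $X$ have law $\nu\in\CL$, with $\dim\nu\le n$. Let $G$ be independent of $X$, let $0<\sigma\le1$, and put $S=\sigma^{-1}\E[G\mid X+\sigma G]$. Then
$$\E\langle A(\nu)S,S\rangle\le Cn\,\frac\Lambda\sigma\log^2\frac{2\Lambda}\sigma.$$
\end{lem}

\begin{remark}
The proof recovers a first Hermite coefficient from a polynomial inequality. This device comes from Pisier's estimate of the $K$-convexity constant; see \cite{Pi}.
\end{remark}

\begin{proof}
By scaling we may assume $\Lambda=1$. The components of $G$ orthogonal to $\Ran A(\nu)$ play no role, so we may also assume that $\nu$ is centered and full-dimensional in $\R^n$.

Let $e^{-V}$ be the density of $Z=X+\sigma G$. Then $0\preceq\nabla^2V\preceq\sigma^{-2}I$ and $S=\nabla V(Z)$. Integration by parts gives
$$J:=\E\,S\otimes S=\E\nabla^2V(Z),\qquad\E\langle S,Z\rangle=n.$$
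Let $T$ be the Brenier map from the Gaussian measure to $\nu$, and let $K=\E\nabla T(G)$. By the Gaussian Poincar\'e inequality and Caffarelli's theorem,
$$A(\nu)\preceq\E(\nabla T(G))^2\preceq K.$$
It is thus enough to bound $\tr(JK)$.

Let $G',G''$ be further independent Gaussians. For $0\le\rho\le1$ put
$$G_\rho=\rho G+\sqrt{1-\rho^2}\,G',\qquad\Phi(\rho)=\E\langle S,T(G_\rho)\rangle.$$
Then $\Phi(0)=0$, and Gaussian integration by parts gives
$$\Phi'(\rho)=\sigma\,\E\tr\big(\nabla^2V(Z)\,\nabla T(G_\rho)\big)\ge0.$$
In particular $\Phi'(0)=\sigma\tr(JK)$.

The vector $Z'=T(G_\rho)+\sigma G''$ has the same law as $Z$. By convexity of $V$,
$$\Phi(\rho)-n=\E\langle\nabla V(Z),Z'-Z\rangle\le\E V(Z')-\E V(Z)=0.$$
Hence $0\le\Phi\le n$ on $[0,1]$.

Expanding in Hermite polynomials, we have $\Phi(\rho)=\sum_{l\ge1}c_l\rho^l$ with
$$\sum_l|c_l|\le[S]_2\,[T(G)]_2\le n/\sigma.$$
Truncate the series at degree $l_0=\lceil\log_2(2/\sigma)\rceil$. The resulting polynomial is bounded by $2n$ on $[0,1/2]$. Markov's inequality for the derivative of a polynomial gives $\sigma\tr(JK)=c_1\le8l_0^2n$.
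\end{proof}

\subsection{Conditioning on a noisy observation}

Let $Y$ be uniform on $B$, let $G_0$ be independent of $Y$, and put $\omega=Y/\Lambda+G_0$. The conditional law $\nu_\omega$ of $Y$ given $\omega$ has density proportional to
$$\chi_B(y)\exp\big(\langle\omega,y\rangle/\Lambda-|y|^2/2\Lambda^2\big),$$
so it belongs to $\CL$. Write $a_\omega$ for its barycenter, $A_\omega=A(\nu_\omega)$ and $\bar A=\E A_\omega$.

\begin{lem}\label{lem:first}
There is a universal $C_1\ge1$ such that $\bar A\succeq\frac12I$ whenever $\Lambda\ge C_1\psi$. Moreover, for all $\Lambda\ge1$, all $r\ge2$ and all matrices $H$,
$$\big[\tr\big(H(\E[A_\omega\mid Y]-\bar A)\big)\big]_r\le C_r\,\psi^2\Lambda^{-1}\|H\|_{\HS}.$$
\end{lem}

\begin{proof}
For a bounded function $h$ on $\R^d$ put $\tilde h(y)=\E h(y/\Lambda+G_0)$. Then $\nabla\tilde h(y)=\Lambda^{-1}\E[G_0h(y/\Lambda+G_0)]$. Testing against unit vectors and using H\"older's inequality, we get $[\nabla\tilde h(Y)]_{r'}\le C_r\Lambda^{-1}[h(\omega)]_{r'}$, where $r'$ is the conjugate exponent. For a unit vector $\theta$, \eqref{eq:poinc} then gives
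$$\E[\langle\theta,a_\omega\rangle h(\omega)]=\E\big[\langle\theta,Y\rangle(\tilde h(Y)-\E\tilde h(Y))\big]\le C_r\psi\Lambda^{-1}[h(\omega)]_{r'}.$$
By duality, $[\langle\theta,a_\omega\rangle]_r\le C_r\psi/\Lambda$. Since $\bar A=I-\E\,a_\omega\otimes a_\omega$, the first assertion follows.

For the second we may assume that $H$ is symmetric. Minkowski's inequality, applied to the rows of $H$, gives
$$[Ha_\omega]_r\le C_r\psi\Lambda^{-1}\|H\|_{\HS},\qquad[HY]_r\le C_r\|H\|_{\HS}.$$
By \eqref{eq:poinc}, $[\langle HY,Y\rangle-\tr H]_r\le C_r\psi\|H\|_{\HS}$.

Now take $h(\omega)=\tr(HA_\omega)$. Differentiating the density of $\nu_\omega$ shows that
$$\nabla h(\omega)=\Lambda^{-1}\operatorname{Cov}_{\nu_\omega}\big(\langle H(y-a_\omega),y-a_\omega\rangle,\,y\big).$$
Since $A_\omega\preceq\Lambda^2I$,
\begin{align*}
|\nabla h(\omega)|&\le\operatorname{Var}_{\nu_\omega}\big(\langle Hy,y\rangle-2\langle Ha_\omega,y\rangle\big)^{1/2}\\
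&\le\E\big[(\langle HY,Y\rangle-\tr H)^2\mid\omega\big]^{1/2}+2\Lambda|Ha_\omega|.
\end{align*}
Therefore $[\nabla h(\omega)]_r\le C_r\psi\|H\|_{\HS}$. Finally, $\tilde h(Y)=\tr(H\,\E[A_\omega\mid Y])$ and $\nabla\tilde h(Y)=\Lambda^{-1}\E[\nabla h(\omega)\mid Y]$. One more application of \eqref{eq:poinc} completes the proof.
\end{proof}

\subsection{Decomposition into measures of small dimension}

\begin{lem}\label{lem:leaf}
Let $\nu\in\CL$ and let $k,L$ be positive integers. Let $D$ be a $d\times d$ matrix of rank at most $k$, with $\|D\|_{\HS}^2\le k$. Then there is a random measure $\nu'\in\CL$ such that
$$\E\nu'=\nu,\qquad\dim\nu'\le4Lk,\qquad\E A(\nu')D=A(\nu)D,$$
and such that, for all $r\ge2$ and all matrices $H$,
\begin{equation}\label{eq:weak}
\big[\langle(A(\nu')-A(\nu))D,H\rangle\big]_r\le C_r\Lambda^2L^{-1/2}\|H\|_{\HS}.
\end{equation}
\end{lem}

\begin{remark}
We use Eldan's stochastic localization \cite{El}, in the form given by Lee and Vempala \cite{LV}. Steering the process so as to constrain the barycenter appears in Klartag's paper \cite{K1}, and the reduction to low dimension under linear constraints goes back to the localization lemma of \cite{KLS}. Slowing the process in a few directions, so that its increments become spread out, is adapted from the sub-isotropic random walks of discrepancy theory \cite{Ba}.
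\end{remark}

\begin{proof}
Translate $\nu$ so that it is centered. We work in $U=\Ran A(\nu)$, and we may replace $D$ by its composition with the orthogonal projection onto $U$. If $\dim U\le Lk$ we take $\nu'=\nu$, so assume $\dim U>Lk$.

\emph{The process.} For $h\in U$ and a symmetric operator $Q$ on $U$, consider the probability measure proportional to $\exp(\langle h,y\rangle-\frac12\langle Qy,y\rangle)\,\nu(dy)$. Call it $\tilde\nu$, and let $a$ and $A$ be its barycenter and covariance. The operator $A$ is positive definite on $U$. Hence the orthogonal projection $\Pi$ of $U$ onto $U\ominus\Ran(AD)$ depends smoothly on $(h,Q)$, and its kernel has dimension at most $k$. Define a linear map $\mathcal K$ from $U$ to matrices by
$$\mathcal Kx=\int yy^*D\,\langle y-a,\Pi x\rangle\,d\tilde\nu(y).$$
Let $\lambda$ be the $(Lk)$-th largest eigenvalue of $\mathcal K^*\mathcal K$. For $t\ge0$ put
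$$\theta=\lambda+\Lambda^4L^{-1}e^{-t},\qquad\Xi=\Pi\,(I+\mathcal K^*\mathcal K/\theta)^{-1/2}.$$
The two factors of $\Xi$ commute, so $0\preceq\Xi\preceq I$. Also $\Xi$ is locally Lipschitz in $(t,h,Q)$.

Let $W$ be a Brownian motion in $U$. The system
$$dh_t=\Xi_t\,dW_t+\Xi_t^2a_t\,dt,\qquad dQ_t=\Xi_t^2\,dt,\qquad h_0=0,\quad Q_0=0,$$
has bounded, locally Lipschitz coefficients, and so has a global strong solution. Let $\nu_t$ be the measure corresponding to $(h_t,Q_t)$. It belongs to $\CL$ because $Q_t\succeq0$. By It\^o's formula, for every bounded function $w$,
\begin{equation}\label{eq:ito}
d\int w\,d\nu_t=\int w(y)\,\langle y-a_t,\Xi_t\,dW_t\rangle\,d\nu_t(y).
\end{equation}
These integrals are bounded martingales. Thus $\nu_t$ almost surely converges weakly to a measure $\nu'\in\CL$, with $\E\nu'=\nu$ and $A_t\to A(\nu')$.

\emph{The covariance.} By \eqref{eq:ito}, $D^*da_t=D^*A_t\Xi_t\,dW_t=0$, so $D^*a_t=0$ for all $t$. It follows that
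$$M_t:=A_tD=\int yy^*D\,d\nu_t.$$
This is a martingale, which proves $\E A(\nu')D=A(\nu)D$. Moreover
$$dM_t=\mathcal K_t(I+\mathcal K_t^*\mathcal K_t/\theta_t)^{-1/2}\,dW_t.$$
The non-zero eigenvalues of the instantaneous covariance of $M$ are the numbers $\lambda'\theta/(\theta+\lambda')$, where $\lambda'$ runs over the non-zero eigenvalues of $\mathcal K^*\mathcal K$. All of them are at most $\theta$. Their sum is at least $Lk\lambda/2$, because $\lambda\le\theta$.

Let $\mathcal V$ be the total quadratic variation of $M$, summed over its entries. If $\|H\|_{\HS}=1$, the total quadratic variation of $\langle M_t,H\rangle$ is therefore at most
$$\int_0^\infty\theta_t\,dt\le\frac{2\mathcal V}{Lk}+\frac{\Lambda^4}L.$$
We have $\|M_t\|_{\HS}\le\Lambda^2\sqrt k$. The Burkholder--Davis--Gundy inequality in Hilbert space gives $[\mathcal V^{1/2}]_r\le C_r\Lambda^2\sqrt k$. The scalar form of the same inequality then gives \eqref{eq:weak}.

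\emph{The dimension.} At each time $s$ we have $\Xi_s^2\succeq\frac12\Pi_s'$, where $\Pi_s'$ is an orthogonal projection whose range has codimension at most $k+Lk\le2Lk$ in $U$. Let $F$ be spanned by the eigenvectors of $Q_t$ with eigenvalues at most $t/4$, and let $\Pi_F$ be the projection onto $F$. Then
$$\frac t4\dim F\ge\tr(\Pi_FQ_t)=\int_0^t\tr(\Pi_F\Xi_s^2)\,ds\ge\frac t2(\dim F-2Lk).$$
So $\dim F\le4Lk$. By the Brascamp--Lieb inequality, $A_t\preceq(\Lambda^{-2}I+Q_t)^{-1}$ on $U$. Hence all but $4Lk$ eigenvalues of $A_t$ are at most $4/t$. Letting $t\to\infty$ gives $\dim\nu'\le4Lk$.
\end{proof}

The coefficients of the stochastic equation are Borel functions of $\nu$, so the construction may be iterated.

\subsection{Proof of Theorem \ref{thm:rep}}

Fix $\sigma,\beta\in(0,1]$ and $\varrho\succeq0$, and put
$$\Lambda=C_1\psi^2/\beta,\qquad L=\lceil\Lambda^4\beta^{-2}\rceil.$$
By Lemma \ref{lem:first}, $\|\bar A^{-1}\|\le2$.

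Let $\lambda_1\ge\cdots\ge\lambda_d$ be the eigenvalues of $\varrho$, with orthonormal eigenvectors $e_1,\ldots,e_d$. For $0\le l\le l_*:=\lfloor\log_2d\rfloor$, let $\Pi_l$ be the orthogonal projection onto the span of the $e_i$ with $2^l\le i<2^{l+1}$. Put
$$D_l=\bar A^{-1}\sum_{i\le l}2^{(l-i)/4}\,\Pi_i.$$
Both the rank of $D_l$ and $\|D_l\|_{\HS}^2$ are at most $2^{l+4}$.

\emph{The probability space.} Start with $\nu^{(l_*+1)}=\nu_\omega$. For $l=l_*,\ldots,0$ in turn, obtain $\nu^{(l)}$ by applying Lemma \ref{lem:leaf} to $\nu^{(l+1)}$, with $D=D_l$ and $k=2^{l+4}$. Write $A^{(l)}=A(\nu^{(l)})$, and let $\mathcal F_l$ be the $\sigma$-algebra generated by $\omega$ and the measures up to and including $\nu^{(l)}$.

Finally, sample $Y$ from $\nu^{(0)}$, take $G$ independent of everything else, and put $Z=Y+\sigma G$. Given $\mathcal F_l$, the vector $Y$ has law $\nu^{(l)}$. In particular the pair $(\omega,Y)$ has the same law as in Lemma \ref{lem:first}.

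\emph{Proof of} (R1). Let $S_l=\sigma^{-1}\E[G\mid Z,\mathcal F_l]$. Gaussian integration by parts, conditionally on $\mathcal F_l$, gives
$$\E\tr\big(A^{(l)}\bar A^{-1}\Pi_l\nabla^2\phi(Z)\big)=\E\langle v_l,\nabla\phi(Z)\rangle,\qquad v_l:=\Pi_l\bar A^{-1}A^{(l)}S_l.$$
Since $\sum_l\Pi_l=I$, we can write
$$I=\sum_lA^{(l)}\bar A^{-1}\Pi_l+(\bar A-A_\omega)\bar A^{-1}+E_1,$$
where
$$E_1:=\sum_l(A_\omega-A^{(l)})\bar A^{-1}\Pi_l.$$
The vector $Z$ is a function of $(Y,G)$, and $G$ is independent of $(\omega,Y)$. So when the middle term is tested against $\nabla^2\phi(Z)$, it may be replaced by
$$E_0:=(\bar A-\E[A_\omega\mid Y])\bar A^{-1}.$$
Thus (R1) holds with $v=\sum_lv_l$ and $E=E_0+E_1$.

\emph{Proof of} (R2). We have $A^{(l)}\preceq\Lambda^2I$ and $\dim\nu^{(l)}\le CL2^l$. Lemma \ref{lem:trace}, applied conditionally on $\mathcal F_l$, gives
\begin{align*}
\E|v_l|^2\le4\Lambda^2\,\E\langle A^{(l)}S_l,S_l\rangle&\le C\,2^lL\Lambda^3\sigma^{-1}\log^2(2\Lambda/\sigma)\\
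&\le C\,2^l\psi^{16}\beta^{-10}\sigma^{-1}\log^2(2/\sigma).
\end{align*}
The vectors $v_l$ lie in the mutually orthogonal spaces $\Ran\Pi_l$, which are invariant under $\varrho$. Hence
$$\E\langle\varrho v,v\rangle\le\sum_l\lambda_{2^l}\,\E|v_l|^2.$$
Since $\sum_l2^l\lambda_{2^l}\le2\tr\varrho$, property (R2) follows with $N=C\psi^{16}$.

\emph{Proof of} (R3). Let $H$ be symmetric. Lemma \ref{lem:first} and the choice of $\Lambda$ give
$$[\tr(E_0H)]_r\le C_r\beta\|H\|_{\HS}.$$
For $E_1$, telescope $A_\omega-A^{(l)}=\sum_{j\ge l}(A^{(j+1)}-A^{(j)})$ and change the order of summation. This gives
$$\tr(E_1H)=\sum_{j=0}^{l_*}\xi_j,\qquad\xi_j=\big\langle(A^{(j+1)}-A^{(j)})D_j,\,H_j\big\rangle,$$
where
$$H_j=H\sum_{l\le j}2^{-(j-l)/4}\,\Pi_l.$$
By Lemma \ref{lem:leaf}, $\E[\xi_j\mid\mathcal F_{j+1}]=0$ and $[\xi_j]_r\le C_r\beta\|H_j\|_{\HS}$. Thus the $\xi_j$, taken in decreasing order of $j$, are martingale differences. The inequalities of Burkholder and Minkowski yield
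\begin{align*}
[\tr(E_1H)]_r^2\le C_r\sum_j[\xi_j]_r^2&\le C_r\beta^2\sum_j\sum_{l\le j}2^{-(j-l)/2}\|H\Pi_l\|_{\HS}^2\\
&\le C_r\beta^2\|H\|_{\HS}^2.
\end{align*}
This proves (R3). The proof of Theorem \ref{thm:rep} is complete, and with it the proofs of Theorem \ref{thm:main} and Corollary \ref{cor:log}.\qed

\begin{thebibliography}{99}

\bibitem{Ba} N. Bansal, \textit{On a generalization of iterated and randomized rounding}, Proc. 51st ACM Symposium on Theory of Computing (2019).

\bibitem{B1} J. Bourgain, \textit{On high dimensional maximal functions associated to convex bodies}, Amer. J. Math. 108 (1986), 1467--1476.

\bibitem{B2} J. Bourgain, \textit{On the $L^p$-bounds for maximal functions associated to convex bodies in $\R^n$}, Israel J. Math. 54 (1986), 257--265.

\bibitem{B3} J. Bourgain, \textit{On the Hardy--Littlewood maximal function for the cube}, Israel J. Math. 203 (2014), 275--293.

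\bibitem{BL} H. J. Brascamp, E. H. Lieb, \textit{On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation}, J. Funct. Anal. 22 (1976), 366--389.

\bibitem{Caf} L. A. Caffarelli, \textit{Monotonicity properties of optimal transportation and the FKG and related inequalities}, Comm. Math. Phys. 214 (2000), 547--563.

\bibitem{Car} A. Carbery, \textit{An almost-orthogonality principle with applications to maximal functions associated to convex bodies}, Bull. Amer. Math. Soc. 14 (1986), 269--273.

\bibitem{DGM} L. Deleaval, O. Gu\'edon, B. Maurey, \textit{Dimension free bounds for the Hardy--Littlewood maximal operator associated to convex sets}, Ann. Fac. Sci. Toulouse Math. 27 (2018), 1--198.

\bibitem{El} R. Eldan, \textit{Thin shell implies spectral gap up to polylog via a stochastic localization scheme}, Geom. Funct. Anal. 23 (2013), 532--569.

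\bibitem{HNW} M. Hormozi, J. Niksi\'nski, B. Wr\'obel, \textit{Dimension-free estimates for full discrete maximal functions associated with Euclidean balls and spheres}, preprint (2026), arXiv:2609.10763.

\bibitem{KLS} R. Kannan, L. Lov\'asz, M. Simonovits, \textit{Isoperimetric problems for convex bodies and a localization lemma}, Discrete Comput. Geom. 13 (1995), 541--559.

\bibitem{K1} B. Klartag, \textit{Eldan's stochastic localization and tubular neighborhoods of complex-analytic sets}, J. Geom. Anal. 28 (2018), 2008--2027.

\bibitem{K2} B. Klartag, \textit{Logarithmic bounds for isoperimetry and slices of convex sets}, Ars Inveniendi Analytica (2023), Paper No. 4.

\bibitem{LV} Y. T. Lee, S. S. Vempala, \textit{Eldan's stochastic localization and the KLS conjecture: isoperimetry, concentration and mixing}, Ann. of Math. 199 (2024), 1043--1092.

\bibitem{Mu} D. M\"uller, \textit{A geometric bound for maximal functions associated to convex bodies}, Pacific J. Math. 142 (1990), 297--312.

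\bibitem{Pi} G. Pisier, \textit{The Volume of Convex Bodies and Banach Space Geometry}, Cambridge Univ. Press, 1989.

\bibitem{SS} D. Spector, C. B. Stockdale, \textit{The weak-type $(1,1)$ bound for the Hardy--Littlewood maximal function is $O(\sqrt n\log n)$}, preprint (2026), arXiv:2609.05377.

\bibitem{St} E. M. Stein, \textit{Topics in Harmonic Analysis Related to the Littlewood--Paley Theory}, Princeton Univ. Press, 1970.

\bibitem{StSt} E. M. Stein, J.-O. Str\"omberg, \textit{Behavior of maximal functions in $\R^n$ for large $n$}, Ark. Mat. 21 (1983), 259--269.

\bibitem{Wr} B. Wr\'obel, \textit{Multivariate Spectral Multipliers}, PhD thesis, Scuola Normale Superiore, Pisa, and Uniwersytet Wroc\l awski, 2014.

\end{thebibliography}
\end{document}
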